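\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\el}{\langle}
\newcommand{\er}{\rangle}
\newcommand{\es}{\varnothing}
\newcommand{\sd}{\triangle}
\newcommand{\ol}{\overline}
\newcommand{\crit}{\mathrm{c}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fil}{\operatorname{fill}}
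\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\allowdisplaybreaks

\title[Spectral gap in the ordered phase]
{Spectral gap throughout the ordered phase\\ of the quantum Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The transverse-field Ising model on $\ZZ^d$, $d\geq2$, is shown to have a
spectral gap at every coupling above the critical one. Its
translation-invariant ground states are then the mixtures of two pure states.
The proof combines an infrared bound with percolation in a pair of
random-parity configurations, the method by which Bj\"ornberg, following
Aizenman, Duminil-Copin and Sidoravicius, treated the critical point.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the ordered phase of the transverse-field Ising
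model at zero temperature. The model has a critical coupling. Below it,
correlations decay exponentially in space and imaginary time~\cite{BG}, and at
the critical coupling the magnetization vanishes~\cite{Bj15}. Above it one
expects two pure phases, each with an energy gap. In one dimension this can be
read off from the exact solution~\cite{Pf,AM}. In higher dimensions it has, to
our knowledge, been approached only for weak transverse field, by perturbative
expansions such as those in~\cite{KT,Mat,BKU,DK}. We prove it here in the whole
ordered phase. Some notation is needed before the result can be stated.

For even $N\geq4$ let $\TT_N=(\ZZ/N\ZZ)^d$, and consider the Hamiltonian
\[
H=-\la\sum_{xy}\s^{(3)}_x\s^{(3)}_y-\de\sum_x\s^{(1)}_x-h\sum_x\s^{(3)}_x
\]
on $\bigotimes_{x\in\TT_N}\mathbb{C}^2$. Here $\s^{(1)},\s^{(2)},\s^{(3)}$ are the
Pauli matrices, the first sum runs over nearest neighbours, $\la,\de>0$ and
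$h\geq0$. An operator is called \emph{diagonal} if it is a function of the
$\s^{(3)}_x$. By the Perron--Frobenius theorem the lowest eigenvalue $E(H)$ is
simple, with a positive unit eigenvector $\Om$. We write $\om_{N,h}$ for the
corresponding state. The limit
\[
p(\la,h)=-\lim_{N\to\infty}N^{-d}E(H)
\]
exists and is convex. Its right derivative $M_+(\la)=\partial_h^+p(\la,0)$ is the
\emph{residual magnetization}, which is nondecreasing in $\la$. The
\emph{critical point} is
\[
\la_\crit=\inf\{\la:M_+(\la)>0\}\in(0,\infty).
\]

A state $\om$ of the infinite system is a \emph{ground state} if
$\om(X^*[H,X])\geq0$ for all local observables $X$, the commutator being a finite
sum. Let $\om^+$ be a weak-$*$ limit point of $\om_{N,h}$ as first $N\to\infty$ and
then $h\downarrow0$. Let $\om^-$ be its image under the global spin flip. Our
main result is as follows.

\begin{theorem}\label{main_thm}
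Let $d\geq2$, $\de>0$, $h=0$ and $\la>\la_\crit$.
\begin{enumerate}
\item There is $\Delta>0$ such that, for every local observable $X$,
\begin{equation}\label{gap_eq}
\om^\pm(X^*[H,X])\geq\Delta\big(\om^\pm(X^*X)-|\om^\pm(X)|^2\big).
\end{equation}
\item Every translation-invariant ground state is a convex combination of
$\om^+$ and $\om^-$. These two states are pure and distinct, and they do not
depend on the choice of limit point.
\end{enumerate}
\end{theorem}

Inequality~\eqref{gap_eq} says that the Hamiltonian in the GNS representation of
$\om^\pm$ has $0$ as a simple eigenvalue and no spectrum in $(0,\Delta)$. The
theorem concerns the infinite system. We make no claim about the spectrum on a
finite torus, or about ground states that are not translation-invariant.

The gap comes from an estimate in space--time. For a finite set
$A=\{(x_1,t_1),\dotsc,(x_k,t_k)\}$ with $t_1\leq\dots\leq t_k$, put
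\begin{equation}\label{corr_eq}
\el\s_A\er=\big\el\Om,\s^{(3)}_{x_1}e^{-(t_2-t_1)(H-E(H))}\s^{(3)}_{x_2}\cdots
\s^{(3)}_{x_k}\Om\big\er,
\end{equation}
and let $\el\s_A;\s_B\er=\el\s_{A\sd B}\er-\el\s_A\er\el\s_B\er$. This quantity is
nonnegative. Distances are measured in the supremum norm.

\begin{theorem}\label{decay_thm}
Let $d\geq2$, $\de>0$, and let $I\subset(\la_\crit,\infty)$ be a compact interval.
There are $c,C>0$ such that, for all $\la\in I$, all $h\in(0,1]$ and all finite
$A,B\subset\ZZ^d\times\RR$,
\[
\limsup_{N\to\infty}\,\el\s_A;\s_B\er\leq C|A|e^{-c\dist(A,B)}.
\]
\end{theorem}

For the classical Ising model, the translation-invariant states were classified
by Bodineau~\cite{Bod06} and, in greater generality, by Raoufi~\cite{Rao}.
Exponential decay of truncated correlations at all subcritical temperatures is
due to Duminil-Copin, Goswami and Raoufi~\cite{DGR}. Their proof rests on
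Pisztora's coarse-graining~\cite{Pis} and on Bodineau's slab
theorem~\cite{Bod05}. The quantum model is a limit of increasingly anisotropic
classical models, and those results provide no estimates that are uniform in this
limit. Our proof uses neither slabs nor the random-cluster model.

We start instead from the method of Bj\"ornberg~\cite{Bj15}, which is the quantum
version of that of Aizenman, Duminil-Copin and Sidoravicius~\cite{ADS}. A
difference of correlations is written as a connection probability for two
superposed random-parity configurations. This probability is then controlled by
local modifications and an infrared bound. At the critical point the infrared
bound shows that there is no infinite cluster. We use it in the ordered phase to
show that the infinite cluster comes close to \emph{every} long path.

The link between the infrared bound and the clusters is the product
$\tau=\s\s'$ of two independent spin fields. It is known that $\tau$ arises from
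assigning random signs to the clusters of a double current, see for
example~\cite{Lis}. The point for us is that, in the presence of sources, the law
of these signs is still dominated by the law of $\tau$
(Lemma~\ref{tau_lem}). A truncated correlation requires a long odd path that
avoids the infinite cluster, and each close approach of the two costs a constant
factor (Proposition~\ref{local_prop}). A gluing step of this kind also appears
in~\cite{DGR}, where it is carried out by a multi-valued map.

The infrared bound, in the exponential form of Section~\ref{irb_sec}, first gives
decay faster than any power (Proposition~\ref{first_prop}). It follows that the
energy is a regular function of $\la$. An inequality of Lebowitz~\cite{Leb} then
shows that disordered regions have a cost proportional to their volume, and a
second pass through the argument gives Theorem~\ref{decay_thm}.
Theorem~\ref{main_thm} is deduced in Section~\ref{proof_sec}.

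From now on $d\geq2$, $\de$ and $I$ are fixed, $\la\in I$, and $h\in(0,1]$ unless
stated otherwise. We set
\[
D=d+1,\qquad m=M_+(\min I)>0.
\]
Constants $c,C$ may change from line to line. They depend only on $d,\de,I$ unless
further dependence is indicated; in particular they do not depend on $h$ or $N$.
By convexity,
\begin{equation}\label{mag_eq}
p(\la,h)-p(\la,0)\geq mh,\qquad\liminf_{N\to\infty}\om_{N,h}(\s^{(3)}_0)\geq m.
\end{equation}

\section{Graphical representations}

We use two representations of the correlations~\eqref{corr_eq}, both described in
detail in~\cite{BG,Bj15}. A \emph{box} of side $L\in\{1,2,\dotsc\}$ is a translate
of $\{0,\dotsc,L-1\}^d$. A \emph{cube} of side $L$ is the product of such a box
with a half-open time interval of length $L$. A \emph{slice} is the product of a
box with a single time. The average of a function $f$ over a cube or slice $Q$ is
written $\ol f_Q$. The torus is always taken large enough to contain the cubes
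under discussion.

\subsection{Space--time spin representation}

The numbers~\eqref{corr_eq} are the moments of a field
$\s:\TT_N\times\RR\to\{-1,1\}$, which is a stationary Markov jump process in the
time variable. We write $\el\cdot\er$ for expectation under its law. Let $\PP$
govern two independent copies $\s,\s'$, and put $\tau=\s\s'$.

Using the thermal state at inverse temperature $\beta$ instead of $\Om$ gives a
field on $\TT_N\times(\RR/\beta\ZZ)$. For fixed $N$, its law on a bounded time
interval converges in total variation to that of $\s$ as $\beta\to\infty$.

By the Lie--Trotter formula these fields are limits of classical Ising
ferromagnets, so they satisfy the Griffiths inequalities. They also inherit the
following inequality of Lebowitz~\cite{Leb}. Consider two Hamiltonians with the
same $\de$, whose diagonal parts are $-\sum_AJ_A\s_A$ and $-\sum_AJ'_A\s_A$, where
$A$ ranges over subsets of $\TT_N$ and $|J'_A|\leq J_A$. Let $\el\cdot\er$ and
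$\el\cdot\er'$ be their ground states, and put $\Gamma(A)=\el\s_A\er-\el\s_A\er'$.
Then
\[
\Gamma(A)\geq\big|\el\s_B\er'\el\s_{A\sd B}\er-\el\s_B\er\el\s_{A\sd B}\er'\big|.
\]
The expression between the bars equals
$\el\s_B\er\Gamma(A\sd B)-\Gamma(B)\el\s_{A\sd B}\er$. Hence
\begin{equation}\label{leb_eq}
\Gamma\geq0\quad\text{and}\quad
\el\s_B\er\,\Gamma(A\sd B)\leq\Gamma(A)+\Gamma(B).
\end{equation}

Let $v$ be a real local diagonal observable, let $V$ be the sum of its translates,
and put $p_v=-\lim N^{-d}E(H+V)$. For a box $\Lambda$, let $V_\Lambda$ be the sum of
the translates of $v$ supported in $\Lambda$. For a cube $Q=\Lambda\times T$, let
$V_Q=\int_TV_\Lambda(\s(\cdot,t))\,dt$.

\begin{lemma}\label{energy_lem}
For disjoint cubes $Q_1,\dotsc,Q_j$ of side $L$,
\[
\Big\el\exp\Big(-\sum_iV_{Q_i}\Big)\Big\er\leq
\exp\big(j\big[(p_v-p)L^D+C(v)L^d\big]\big).
\]
\end{lemma}
\begin{proof}
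Let $U(t)$ be the sum of $V_\Lambda$ over the bases $\Lambda$ of those cubes that
meet time $t$. By the Feynman--Kac formula, the left side is a matrix element of a
product of operators $e^{-s(H+U(t)-E(H))}$. Taking norms bounds it by
\[
\exp\Big(-\int[E(H+U(t))-E(H)]\,dt\Big).
\]
Deleting the couplings across the boundary of a box changes ground-state energies
by $O(L^{d-1})$. Once they are deleted, each box contributes
$E(H_\Lambda+V_\Lambda)-E(H_\Lambda)$ to the integrand, where $H_\Lambda$ is the
Hamiltonian of the isolated box. Tiling a large torus with copies of $\Lambda$
shows that this contribution is $(p-p_v)L^d+O(L^{d-1})$.
\end{proof}

\subsection{Random-parity representation}

In this subsection $\beta<\infty$, and we work on $\TT_N\times(\RR/\beta\ZZ)$.
Let $S$ be a finite set of points, the \emph{sources}. A configuration $\psi$
consists of:
\begin{itemize}
\item a finite set of \emph{bridges}, each joining two neighbouring sites at one
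time;
\item a finite set of points called \emph{ghost-bonds};
\item a labelling of each time circle by `even' and `odd', which changes exactly
at the sources, the ghost-bonds and the endpoints of bridges.
\end{itemize}
Define a measure $W_S$ as follows. Take the bridges and ghost-bonds to be Poisson
processes of rates $\la$ and $h$, sum over the admissible labellings, and insert
the weight $e^{-2\de|O|}$, where $|O|$ is the length of the odd set $O$. Expansion
in the eigenbasis of the $\s^{(1)}_x$ gives~\cite{BG,CI}
\[
\el\s_S\er=W_S(1)/W_\es(1).
\]
The odd set and the bridges form disjoint loops and paths. Each source $a$ is the
end of exactly one such path $\gamma_a$, whose other end is a source or a
ghost-bond.

Take $(\psi_1,\psi_2)$ from $W_S\otimes W_\es/W_\es(1)^2$. Add a Poisson process of
rate $4\de$, and call its points \emph{cuts} when they are even in both
labellings. The resulting measure $\QQ_S$ has total mass $\el\s_S\er\leq1$.

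Two points belong to the same \emph{cluster} if they can be joined using bridges
of either configuration and time intervals without cuts. A cluster is
\emph{grounded} if it contains a ghost-bond of either configuration. Let $\cC$ be
the union of the grounded clusters; it plays the part of the infinite cluster. For
a finite set $B$, let $\cF_B$ be the event that every cluster outside $\cC$
contains an even number of points of $B$.

\subsubsection{Switching lemma}

The following is a version of the switching lemma of~\cite{BG,CI}. We include
the proof since we need arbitrary sets $B$.

\begin{lemma}\label{sw_lem}
$\el\s_{S\sd B}\er\el\s_B\er=\QQ_S(\cF_B)$.
\end{lemma}
\begin{proof}
The left side is the mass of $W_{S\sd B}\otimes W_B/W_\es(1)^2$, to which we add
cuts by the same rule. Under this measure $\cF_B$ always holds, because the odd
paths of $\psi_2$ contain no cuts.

Under either measure, fix the union of the bridges, the union of the ghost-bonds,
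the cuts, and the set $O_1\sd O_2$ on which the labellings differ. Apart from
constants and powers of $\la,h,4\de$, the density of a configuration is
\[
e^{-2\de(|O_1|+|O_2|)}\,e^{-4\de|(O_1\cup O_2)^c|}
=e^{-4\de\beta N^d+2\de|O_1\sd O_2|}.
\]
It is therefore determined by the fixed data, as is the event $\cF_B$. It remains
to show that, on $\cF_B$, the two measures allow equally many configurations with
the given data.

Choose paths inside the clusters which join the points of $B$ in pairs or to
ghost-bonds. Along their sum modulo $2$, reverse both labellings and move each
bridge and terminal ghost-bond to the other configuration. This preserves the
fixed data, and changes the sources of both configurations by $B$. It is the
required bijection.
\end{proof}

Define a field $\tau^+$ by giving the sign $+1$ to $\cC$ and independent fair
signs to the remaining clusters. Let $\tau^-$ be obtained by reversing all the
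random signs. Thus
\begin{equation}\label{sum_eq}
\tau^++\tau^-=2\cdot\one_\cC.
\end{equation}

\begin{lemma}\label{tau_lem}
For every $S$ and every measurable $F\geq0$,
$\QQ_S[F(\tau^\pm)]\leq\PP[F(\tau)]$.
\end{lemma}
\begin{proof}
Averaging over the signs and using Lemma~\ref{sw_lem},
\[
\QQ_S\Big[\prod_{u\in B}\tau^\pm(u)\Big]=\QQ_S(\cF_B)
=\PP\Big[\s_S\prod_{u\in B}\tau(u)\Big].
\]
These moments determine the finite-dimensional distributions. Hence
$\QQ_S[F(\tau^\pm)]=\PP[\s_SF(\tau)]$, and the claim follows from $\s_S\leq1$.
\end{proof}

Now let $A,B$ be disjoint and $S=A\cup B$. By Lemma~\ref{sw_lem},
$\el\s_A;\s_B\er=\QQ_S(\cF_B^c)$. Suppose that a cluster outside $\cC$ contains an
odd number of points of $B$. The odd paths of $\psi_1$ from these points cannot
end at ghost-bonds, and cannot all end in $B$. One of them must end in $A$, so
\begin{equation}\label{cov_eq}
\el\s_A;\s_B\er\leq\sum_{a\in A}
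\QQ_S(\gamma_a\text{ ends in }B,\ \gamma_a\cap\cC=\es).
\end{equation}
Here and below $\gamma_a$ is the path in $\psi_1$.

\subsubsection{Local modifications}

In discrete time, one could join two nearby clusters by opening edges
independently of all parities. Here each new bridge changes a labelling. We
therefore alter only $\psi_2$, which leaves $\gamma_a$ in place.

\begin{proposition}\label{local_prop}
Fix $a\in S$ and a family of disjoint cubes of side $r\geq2$. There are
$\rho_r\geq e^{-Cr^D}$ and $\rho_r(h)>0$, independent of $N,\beta,S$ and $\la\in I$,
such that for all $k$:

\smallskip\noindent
\textup{(A)} $\QQ_S(\gamma_a\cap\cC=\es,\ \text{at least $k$ cubes meet both
$\gamma_a$ and $\cC$})\leq(1-\rho_r)^k$;

\smallskip\noindent
\textup{(B)} $\QQ_S(\gamma_a\cap\cC=\es,\ \text{at least $k$ cubes meet
$\gamma_a$})\leq(1-\rho_r(h))^k$.
\end{proposition}
\begin{proof}
Condition on $\psi_1$, and discard the cubes not met by $\gamma_a$. By the
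\emph{content} of a remaining cube we mean the bridges of $\psi_2$ with both
endpoints in it, together with the points of the rate-$4\de$ process in it.
Condition on all other bridges and points, on all ghost-bonds, and on the labels
of $\psi_2$ outside these cubes and at their top and bottom faces.

The contents of different cubes are now independent. In each cube the bridges
form a Poisson process subject to a parity constraint at each site, tilted by a
weight with values in $[e^{-2\de r^D},1]$. Call the cube \emph{solid} if it
contains no point of the rate-$4\de$ process, and each of its edges carries a
bridge of $\psi_2$. A solid cube lies within one cluster.

Given the parities of the numbers of bridges on all edges, these numbers are
independent under the Poisson law. Each is nonzero with probability at least
$1-1/\cosh(\la r)$. A cube is thus solid with conditional probability at least
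\[
e^{-6\de r^D}\big(1-1/\cosh(\la r)\big)^{dr^d}\geq e^{-Cr^D}=:\rho_r.
\]

Reveal the contents one cube at a time. An unrevealed cube is \emph{reached} if it
contains a ghost-bond, or if it is joined to one by a path in a cluster that meets
no unrevealed cube before its arrival. This can be decided from what has been
revealed. As long as some cube is reached, reveal one such cube.

When the procedure stops, every cube meeting $\cC$ has been revealed. Indeed,
otherwise follow a path from a ghost-bond to an unrevealed cube; the first
unrevealed cube on it is reached. If a reached cube turns out to be solid, then it
lies in $\cC$, and $\gamma_a$ meets $\cC$. On the event in (A), therefore, at least
$k$ cubes are revealed and none is solid. This proves (A).

For (B), count the ghost-bonds of $\psi_2$ as part of the content. By the same
computation, the cubes are independently solid and contain a ghost-bond, each with
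probability at least $\rho_r(h)=\rho_r(1-1/\cosh(hr))$.
\end{proof}

Tile space--time with cubes of side $2$, insert (B) in~\eqref{cov_eq}, and let
$\beta\to\infty$ through even integers. This gives
\begin{equation}\label{crude_eq}
\el\s_A;\s_B\er\leq|A|\,e^{-c(h)\dist(A,B)}
\end{equation}
for all $N$, with distances taken in the torus. We need this crude bound only to
justify an exchange of limits.

To use (A), t ile $\ZZ^d\times\RR$ with cubes $Q_z$ of side $r$, indexed by
$z\in\ZZ^D$, with the origin in $Q_0$. Paths in $\ZZ^D$ are nearest-neighbour and
self-avoiding. Let $\cE(r,k,n)$ be the event that some path from $0$ to
$\{\|z\|=n\}$, staying in $\{\|z\|\leq n\}$, has fewer than $k$ points $z$ with
$\ol{\tau^+}_{Q_z}+\ol{\tau^-}_{Q_z}>0$.

By~\eqref{sum_eq}, a cube with this property meets $\cC$. If
$\dist(A,B)\geq(n+1)r$ and $N,\beta$ are large, then \eqref{cov_eq} and (A) give
\begin{equation}\label{reduce_eq}
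\el\s_A;\s_B\er\leq|A|\Big((1-\rho_r)^k+
\max_{a\in A}\QQ_{S-a}\big(\cE(r,k,n)\big)\Big).
\end{equation}
The last term will be estimated through Lemma~\ref{tau_lem}, so the location of
the sources will play no further role.

\section{The infrared bound}\label{irb_sec}

We return to the ground state. A \emph{flow} $\Phi=(F,g)$ consists of bounded
measurable functions of time with compact support: a function $F_{xy}$ for each
edge, oriented once and for all, and a function $g_x$ for each site. Write
\[
\Phi(\s)=\sum_{xy}\int F_{xy}(t)\big(\s(y,t)-\s(x,t)\big)\,dt
+\sum_x\int g_x(t)\,d\s(x,t),
\]
and let $\|\Phi\|_2^2=\sum_{xy}\int F_{xy}^2+\sum_x\int g_x^2$. The next lemma is an
exponential form of the space--time infrared bound of~\cite{Bj13}.

\begin{lemma}\label{irb_lem}
If $\|g\|_\infty\leq1$ then $\el e^{\Phi(\s)}\er\leq e^{C\|\Phi\|_2^2}$.
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality it suffices to treat $F$ and $g$ separately,
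allowing $\|g\|_\infty\leq2$. By approximation we may assume that they are step
functions.

The Gaussian domination theorem of Fr\"ohlich, Simon and Spencer~\cite{FSS}
concerns vector spins $s_x$ on $\TT_N$ with coupling $Js_x\cdot s_y$ and an
arbitrary common single-site measure of bounded support. It states that
\[
\Big\el\exp\sum_{xy}f_{xy}\cdot(s_y-s_x)\Big\er\leq
\exp\Big(\frac1{2J}\sum_{xy}|f_{xy}|^2\Big).
\]
Apply it to the Lie--Trotter approximation, with $s_x$ the vector of all spins
above $x$. The couplings in time and the field $h$ are absorbed in the single-site
measure. In the limit we get
$\el e^{(F,0)(\s)}\er\leq\exp(\frac1{2\la}\sum_{xy}\int F_{xy}^2)$.

Next, $\el e^{(0,g)(\s)}\er$ is the expectation in $\Om$ of a product of operators
$e^{-s(H^g-E(H))}$, one for each interval on which $g$ is constant. Here $s$ is
the length of the interval and
$H^g=e^{-\sum g_x\s^{(3)}_x}He^{\sum g_x\s^{(3)}_x}$. The Hermitian part of $H^g$ is
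\[
H-\de\sum_x(\cosh2g_x-1)\s^{(1)}_x\ \geq\ E(H)-\de\sum_x(\cosh2g_x-1).
\]
A matrix $Y$ with Hermitian part at least $-\kappa$ satisfies
$\|e^{-sY}\|\leq e^{s\kappa}$. Hence
$\el e^{(0,g)(\s)}\er\leq\exp(\de\sum_x\int(\cosh2g_x-1))$, as required.
\end{proof}

\begin{lemma}\label{dev_lem}
Let $Q_1,\dotsc,Q_j$ be disjoint cubes of side $L$, and let $0<\eta\leq1$.
\begin{enumerate}
\item[(i)] If each $q_i\subseteq Q_i$ is a cube or slice of side $\ell$, then
\[
\PP\big(|\ol\s_{q_i}-\ol\s_{Q_i}|\geq\eta\text{ for all }i\big)
\leq\big(2e^{-c\eta^2\ell^{d-1}}\big)^j.
\]
\item[(ii)] $\PP\big(|\ol\tau_{Q_i}-\ol\s_{Q_i}\ol{\s'}_{Q_i}|\geq\eta
\text{ for all }i\big)\leq\big(2e^{-c\eta^2L^{d-1}}\big)^j$.
\item[(iii)] $\limsup_{N\to\infty}\PP(\ol\s_{Q_1}\leq m/2)\leq2e^{-cL^{d-1}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ be a bounded function with integral zero on a cube of side $s$. Then
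$\sum_x\int f\s\,dt=\Phi(\s)$ for a flow supported in that cube, with
$\|\Phi\|_\infty\leq2s\|f\|_\infty$. To see this, let $P_k$ average over the first
$k$ coordinates of the cube, and write $f=\sum_{k=1}^D(P_{k-1}f-P_kf)$. The $k$th
term has mean zero along every line in direction $k$, and we sum or integrate by
parts along these lines.

Suppose $q\subseteq Q$ are cubes of sides $\ell$ and $L$. Interpolate between them
by nested cubes of sides $\min(2^k\ell,L)$. The difference of two consecutive
averages is given by a flow of supremum norm at most $C(2^k\ell)^{-d}$. Its
$L^2$-norm is thus at most $C(2^k\ell)^{(1-d)/2}$. Since $d\geq2$ we may sum over
$k$, obtaining
\begin{equation}\label{flow_eq}
\ol\s_q-\ol\s_Q=\Phi(\s),\qquad\|\Phi\|_\infty\leq C\ell^{-d},\qquad
\|\Phi\|_2^2\leq C\ell^{1-d},
\end{equation}
with $\Phi$ supported in $Q$. The same holds if $q$ is a slice. Indeed, its
average differs from that of a cube of side $\ell$ containing it by
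$(0,g)(\s)$, where $g$ is supported in that cube and $|g|\leq\ell^{-d}$.

For (i), let $\Phi_i$ be the flow~\eqref{flow_eq} for $q_i\subseteq Q_i$. Apply
Lemma~\ref{irb_lem} to $b\sum_i\pm\Phi_i$ with $b=c_0\eta\ell^{d-1}$ and $c_0$
small. The supports are disjoint, so by Markov's inequality each of the $2^j$
choices of signs contributes at most $\exp(-jb\eta+Cjb^2\ell^{1-d})$.

For (ii), condition on $\s'$ and argue in the same way with the functions
$f=L^{-D}(\s'-\ol{\s'}_{Q_i})\one_{Q_i}$.

For (iii), let $Q\supseteq Q_1$ have side $R$. Lemma~\ref{energy_lem} with
$v=h\s^{(3)}_0$, together with~\eqref{mag_eq}, gives
\[
\PP(\ol\s_Q\leq3m/4)\leq\exp(-hmR^D/4+CR^d).
\]
Combine this with (i) for $\eta=m/4$, and let first $N$ and then $R$ tend to
infinity.
\end{proof}

\section{Decay of truncated correlations}

\subsection{A first bound}

\begin{proposition}\label{first_prop}
If $\dist(A,B)=n\geq2$ then
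\[
\limsup_{N\to\infty}\,\el\s_A;\s_B\er\leq C|A|e^{-c(\log n)^2}.
\]
\end{proposition}
\begin{proof}
We may assume that $n$ is large. Put
\[
r=\lceil(\log\log n)^2\rceil,\qquad L=r\lceil(\log n)^2\rceil,\qquad
j=\lfloor n/(2L)\rfloor.
\]
Group the cubes of side $r$ into a grid of cubes of side $L$. Call such an
$L$-cube \emph{clean} for a field if that field has positive average on each of
its $r$-cubes.

Suppose that $\cE(r,j/2,\lfloor n/r\rfloor-1)$ occurs. The $L$-cubes visited by
the corresponding path contain a path of $j$ cubes starting at the origin. Fewer
than $j/2$ of these are clean for both $\tau^+$ and $\tau^-$. So for one of the two
fields, at least $j/4$ are not clean. By Lemma~\ref{tau_lem} and~\eqref{reduce_eq},
after letting $\beta\to\infty$,
\begin{equation}\label{first_eq}
\el\s_A;\s_B\er\leq|A|\big((1-\rho_r)^{j/2}+2\PP(\cE')\big).
\end{equation}
Here $\cE'$ is the event that some path of $j$ cubes of side $L$, starting at the
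origin, has at least $j/4$ cubes that are not clean for $\tau$.

By Lemma~\ref{dev_lem}(iii), every $L$-cube $Q$ within distance $n$ of the origin
satisfies $\ol\s_Q,\ol{\s'}_Q>m/2$, except on an event whose upper limiting
probability is at most $Cn^De^{-cL}$. If such a cube is not clean for $\tau$, then
it contains an $r$-cube $q$ for which
\[
|\ol\s_q-\ol\s_Q|\geq\tfrac m4,\quad\text{or}\quad
|\ol{\s'}_q-\ol{\s'}_Q|\geq\tfrac m4,\quad\text{or}\quad
|\ol\tau_q-\ol\s_q\ol{\s'}_q|\geq\tfrac{m^2}{16}.
\]
Given $i$ distinct cubes $Q$, sum over the choices of $q$ and of the alternative,
and apply Lemma~\ref{dev_lem} to the most frequent alternative. The probability
that each of the $i$ cubes contains such a $q$ is then at most $\theta^i$, where
\[
\theta=3L^D(2e^{-cr})^{1/3}.
\]
Since $\log L=o(r)$, we have $\theta\to0$ as $n\to\infty$. Summing over paths and
subsets,
\[
\limsup_{N\to\infty}\PP(\cE')\leq Cn^De^{-cL}+(4D)^j\theta^{j/4}
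\leq Ce^{-c(\log n)^2}.
\]
Finally $\rho_r\geq e^{-Cr^D}=n^{-o(1)}$ and $j=n^{1-o(1)}$, so the first term
in~\eqref{first_eq} is smaller still.
\end{proof}

\subsection{Regularity of the energy}

The infrared bound controls differences between block averages, but does not
prevent many of them from being close to zero together. The next result will
allow us to exclude this.

\begin{proposition}\label{reg_prop}
Let $v=\sum_Ac_A\s_A$ be a finite convex combination of monomials, where the sets
$A\subset\ZZ^d$ have even size. Let $\pi(a)=p_{-av}$ be the value of $p$ for the
Hamiltonian $H-aV$. There is $a_0=a_0(I)>0$ such that, for all $h\in[0,1]$ and
$0<a\leq a_0$,
\[
\pi(a)+\pi(-a)-2\pi(0)\leq C(v)a^{3/2}.
\]
\end{proposition}
\begin{proof}
By continuity we may take $h>0$. Write $p_N,\pi_N$ for the finite-volume
quantities. Second-order perturbation theory gives
\[
\partial_\la^2p_N=\sum_{i=1}^d\sum_{xy}\int_\RR
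\el\s_{\{0,e_i\}\times\{0\}};\s_{\{x,y\}\times\{t\}}\er\,dt.
\]
Apply Proposition~\ref{first_prop} on a slightly larger interval than $I$. The
bound~\eqref{crude_eq} allows the use of the reverse Fatou lemma as $N\to\infty$,
both in this formula and in a further integral over $\la$. It follows that, for
$s$ small enough depending on $I$,
\begin{equation}\label{curv_eq}
p(\la+s,h)+p(\la-s,h)-2p(\la,h)\leq Cs^2,
\end{equation}
with $C$ independent of $h$.

Compare the ground states of $H-aV$ and $H+aV$ by means of~\eqref{leb_eq}. For
large $N$, the Griffiths inequalities and~\eqref{mag_eq} show that the first of
these states gives $\s_x\s_y$ expectation at least $m^2/2$. A set of even size is
a symmetric difference of finitely many edges. Induction in~\eqref{leb_eq},
together with translation-invariance, therefore yields
\[
\Gamma(A)\leq C(A)\sum_{i=1}^d\Gamma(\{0,e_i\})
=C(A)\big(\partial_\la\pi_N(a)-\partial_\la\pi_N(-a)\big).
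\]
The function $\pi_N(\pm a)$ is convex in $\la$ and lies within $a$ of $p_N$. The
last difference is thus at most
\[
\big(p_N(\la+s,h)+p_N(\la-s,h)-2p_N(\la,h)+4a\big)/s.
\]
Taking $s=\sqrt a$ in~\eqref{curv_eq} gives $\limsup_N\Gamma(A)\leq C(A)\sqrt a$.
The claim follows since, by convexity in $a$,
\[
\pi_N(a)+\pi_N(-a)-2\pi_N(0)\leq a\big(\pi_N'(a)-\pi_N'(-a)\big)
=a\sum_Ac_A\Gamma(A).\qedhere
\]
\end{proof}

\begin{lemma}\label{small_lem}
For every $\eps>0$ and all $L\geq L_0(\eps,d,\de,I)$, any disjoint cubes
$Q_1,\dotsc,Q_j$ of side $L$ satisfy
\[
\PP(|\ol\s_{Q_i}|<m/4\text{ for all }i)\leq\eps^j.
\]
\end{lemma}
\begin{proof}
Fix $\ell$, and let $v$ be the square of the average spin in a box of side $\ell$.
By convexity, the Griffiths inequality and~\eqref{mag_eq}, we have
$\pi(a)-\pi(0)\geq am^2$. Proposition~\ref{reg_prop} then provides $a=a(\ell)>0$
such that
\[
\pi(0)-\pi(-a)\geq\tfrac34am^2.
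\]
Let $Y_Q$ be the mean of $\ol\s_q^{\,2}$ over all slices $q\subset Q$ of side
$\ell$. Then $V_Q\leq L^DY_Q$. Lemma~\ref{energy_lem}, applied to $av$, gives
\begin{equation}\label{vol_eq}
\PP(Y_{Q_i}\leq m^2/2\text{ for all }i)\leq
\exp\big(-j\big[\tfrac14am^2L^D-C(\ell)L^d\big]\big).
\end{equation}

Suppose instead that $Y_Q>m^2/2$ and $|\ol\s_Q|<m/4$. Then a proportion at least
$m^2/4$ of the slices have $|\ol\s_q|\geq m/2$, and these satisfy
$|\ol\s_q-\ol\s_Q|\geq m/4$. Choose one slice uniformly and independently in each
cube, and apply Lemma~\ref{dev_lem}(i). We obtain
\begin{equation}\label{frac_eq}
\PP(Y_{Q_i}>m^2/2\text{ and }|\ol\s_{Q_i}|<m/4\text{ for all }i)
\leq\big(8m^{-2}e^{-c\ell^{d-1}}\big)^j,
\end{equation}
uniformly in $L\geq\ell$.

Given $\eps'\in(0,1)$, choose first $\ell$ and then $L_0$ so that both
\eqref{vol_eq} and \eqref{frac_eq} are at most $(\eps')^j$, for every $j$. On the
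event in the lemma, one of the two alternatives holds for at least half of the
cubes. Its probability is therefore at most $(4\sqrt{\eps'})^j$.
\end{proof}

\subsection{Proof of Theorem~\ref{decay_thm}}

Use a grid of cubes $Q_z$, $z\in\ZZ^D$, of a fixed side $L$ to be chosen. We
abbreviate $\ol f_{Q_z}$ to $\ol f_z$. Call $z$ \emph{defective} for a field $f$ if
\[
\ol f_z\,\ol f_{z'}<(m^2/32)^2\quad\text{for some neighbour $z'$ of $z$.}
\]
We claim that, for any $\eps>0$, we can choose $L$ independently of $h$ and
$\la\in I$ so that
\begin{equation}\label{peierls_eq}
\limsup_{N\to\infty}\PP(\text{every $z\in J$ is defective for }\tau)\leq\eps^{|J|}
\end{equation}
for all finite $J\subset\ZZ^D$.

Let $\hat Q_z$ be the cube of side $3L$ with the same centre as $Q_z$. Say that
there is a \emph{fault} at $z$ if one of the following holds, either as written or
with $\s$ and $\s'$ interchanged:
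\begin{itemize}
\item $|\ol\s_z|<m/4$;
\item $|\ol\s_{z'}-\ol\s_{\hat Q_z}|\geq m/4$ for some $z'$ equal or adjacent to $z$;
\item $|\ol\tau_z-\ol\s_z\ol{\s'}_z|\geq m^2/32$.
\end{itemize}
Suppose there is no fault at $z$ or at its neighbours. On these sites $\ol\s$ has
a constant sign, and so does $\ol{\s'}$. Hence $\ol\tau$ has a constant sign and
modulus greater than $m^2/32$, and $z$ is not defective.

If all of $J$ is defective, there are consequently at least $|J|/C$ faults of a
single type whose cubes $\hat Q_z$ are disjoint, and there are at most $C^{|J|}$
ways to select them. Lemmas~\ref{dev_lem} and~\ref{small_lem} now
give~\eqref{peierls_eq}. By Lemma~\ref{dev_lem}(ii) and (iii), we may also assume
that
\begin{equation}\label{sign_eq}
\limsup_{N\to\infty}\PP(\ol\tau_0<0)\leq1/4.
\end{equation}
We fix $\eps$ so that $4\sqrt\eps$ is at most the constant $\eps_0$ of
Lemma~\ref{app_lem} in the Appendix. This fixes $L$.

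Next we pass to infinite volume. Fix a set of sources $S$, and take any sequence
$N\to\infty$. Let $\beta=\beta_N$ grow so fast that, in the limit, the thermal law
and the ground-state law agree on every bounded region. Along a subsequence, the
law of $(\ol\tau_z)_z$ under $\PP$ converges weakly to a translation-invariant
measure $\bP$ on $[-1,1]^{\ZZ^D}$. Along a further subsequence, the law of
$(\ol{\tau^+}_z,\ol{\tau^-}_z)_z$ under $\QQ_S$ converges to a measure $\bQ$ of
mass at most $1$. By Lemma~\ref{tau_lem}, both marginals of $\bQ$ are dominated by
$\bP$.

The events in~\eqref{peierls_eq} and~\eqref{sign_eq} are open, so these bounds
hold for $\bP$. Also, the covariance of $\tau_A$ and $\tau_B$ under $\PP$ is
\[
\el\s_{A\sd B}\er^2-\el\s_A\er^2\el\s_B\er^2\in\big[0,2\el\s_A;\s_B\er\big].
\]
Proposition~\ref{first_prop} thus shows that $\bP$ is mixing on polynomials in the
block averages. In particular $\bP$ is ergodic.

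For $\cB\subset\ZZ^D$, let $\cG(\cB)$ be the set of points that neither belong to
nor are enclosed by a component of $\cB$; see the Appendix for the precise
definition. First let $\cB$ be the set of defective points under $\bP$. By
Lemma~\ref{app_lem}(a) and (d), the averages $\ol\tau_z$ are almost surely nonzero
and of one sign on $\cG(\cB)$. The event that they are negative somewhere on
$\cG(\cB)$ is translation-invariant. By Lemma~\ref{app_lem}(b) and~\eqref{sign_eq}
its probability is at most $1/2$, and so it is $0$. By domination, the same
conclusion holds under $\bQ$ for each of the two fields.

Now let $\cB$ be the set of points that are defective for $\tau^+$ or for
$\tau^-$. For finite nonempty $J$,
\[
\bQ(J\subseteq\cB)\leq2\cdot2^{|J|}\eps^{|J|/2}\leq\eps_0^{|J|}.
\]
The set $\cG(\cB)$ decreases as $\cB$ increases, so both $\ol{\tau^+}_z$ and
$\ol{\tau^-}_z$ are positive on it, $\bQ$-almost everywhere.
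Lemma~\ref{app_lem}(c) therefore gives $\bQ(\cE(L,n/2,n))\leq e^{-n}$. This event is
closed, so
\[
\limsup_{N\to\infty}\QQ_S(\cE(L,n/2,n))\leq e^{-n}.
\]
Inserting this in~\eqref{reduce_eq}, we find that if $\dist(A,B)\geq(n+1)L$ then
\[
\limsup_{N\to\infty}\,\el\s_A;\s_B\er\leq|A|\big((1-\rho_L)^{n/2}+e^{-n}\big).
\]
As $L$ does not depend on $h$ or on $\la\in I$, the theorem is proved.\qed

\section{Proof of the main result}\label{proof_sec}

We use the following standard facts on quantum spin systems,
see~\cite[Sections 5.3 and 6.2]{BR}. The finite-volume dynamics converge in norm
on local observables to an infinite-volume dynamics $\alpha_s$. Limits of
finite-volume ground states are ground states. In the GNS representation
$(\cH,\Om)$ of a ground state, $\alpha_s$ is implemented by a Hamiltonian
$\mathsf H\geq0$ with $\mathsf H\Om=0$. The vectors $X\Om$ with $X$ local form a
core for $\mathsf H$, and $\mathsf HX\Om=[H,X]\Om$. If the kernel of $\mathsf H$ is
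one-dimensional, then the state is pure. Finally, a translation-invariant state is
a ground state if and only if it minimizes the energy per site among
translation-invariant states~\cite{BKR}.

\subsection{The gap}

Fix $h>0$, and let $\om_h$ be the limit of $\om_{N,h}$ along a subsequence. In its
GNS representation consider the vectors
\[
\xi=\s^{(3)}_{A_0}e^{-t_1\mathsf H}\s^{(3)}_{A_1}\cdots
e^{-t_k\mathsf H}\s^{(3)}_{A_k}\Om,
\]
where $t_i>0$ and $\s^{(3)}_A=\prod_{x\in A}\s^{(3)}_x$ for finite $A\subset\ZZ^d$.

For any nonnegative operator $\mathsf H$,
\[
e^{-t\mathsf H}=\frac1\pi\int_\RR\frac{t}{s^2+t^2}\,e^{is\mathsf H}\,ds.
\]
This expresses imaginary-time correlations as averages of real-time correlations,
and the latter converge along the subsequence. It follows that
$\el\xi,e^{-t\mathsf H}\xi\er-|\el\Om,\xi\er|^2$ is a limit of covariances
$\el\s_A;\s_B\er$, where $|A|$ does not depend on $t$, $A$ lies at times at most
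$0$, and $B$ lies at times at least $t$. By Theorem~\ref{decay_thm} it is at most
$C(\xi)e^{-ct}$. The spectral measure of $\xi-\el\Om,\xi\er\Om$ is therefore
supported in $[c,\infty)$.

Let $\cH_0$ be the closed span of the vectors $\xi$. It is invariant under every
$\s^{(3)}_x$ and every $e^{-t\mathsf H}$. It is then invariant under
$e^{is\mathsf H}$, and hence under $\alpha_s(\s^{(3)}_x)$. The derivative of this
last operator at $s=0$ is a nonzero multiple of $\s^{(2)}_x$, because $\de>0$. The
$\s^{(2)}_x$ and $\s^{(3)}_x$ generate all local observables, so $\cH_0=\cH$.

We conclude that $\mathsf H\geq c$ on the orthogonal complement of $\Om$. In other
words, $\om_h$ satisfies~\eqref{gap_eq} with $\Delta=c$, for the Hamiltonian with
field $h$. The constant does not depend on $h$, and letting $h\downarrow0$ proves
part (1) for $\om^+$. It holds for $\om^-$ by symmetry.

\subsection{The ground states}

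Now let $h=0$. By part (1) the states $\om^\pm$ are pure. They are
translation-invariant, and $\pm\om^\pm(\s^{(3)}_0)\geq m$ by~\eqref{mag_eq}. The
averages of $\s^{(3)}_x$ over large boxes converge weakly to different scalars in
their two irreducible representations, which are thus inequivalent.

Let $\om$ be any translation-invariant ground state, and let $A\subset\ZZ^d$ have
even size. Use $\om$ as a trial state for $H-aV$ with $v=\s^{(3)}_A$. This gives
$\pi(a)-\pi(0)\geq a\,\om(\s^{(3)}_A)$ for all real $a$. The convex function $\pi$
is differentiable at $0$ by Proposition~\ref{reg_prop}. Hence
$\om(\s^{(3)}_A)=\pi'(0)=\om^+(\s^{(3)}_A)$.

Let $\bar\om$ be the average of $\om$ and its spin-flipped image. We have shown
that $\bar\om$ and $\frac12(\om^++\om^-)$ induce the same probability measure $\nu$
on the configurations $\eta\in\{-1,1\}^{\ZZ^d}$ of the $\s^{(3)}_x$. We claim that
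there is only one translation-invariant ground state inducing $\nu$. The argument
represents a ground state by the square root of a classical measure, in the spirit
of~\cite{Mat}.

Write $\eta^x$ for $\eta$ flipped at $x$, and $\nu^x$ for the image of $\nu$ under
this flip. We first check that $\nu^x\leq C\nu$. In finite volume, let $H'$ be
obtained from $H$ by removing the diagonal terms that involve $x$. By the
Feynman--Kac formula, the entries of $e^{-H}$ and $e^{-H'}$ agree up to a factor
$e^{\pm(2d\la+h)}$. Flipping $\eta_x$ changes an entry $e^{-H'}(\eta,\cdot)$ by a
factor at most $\coth\de$. Since $e^{-H}\Om$ is a multiple of $\Om$, we get
$\Om(\eta^x)\leq C\Om(\eta)$, and the resulting bound on probabilities passes to the
limit.

Put $r_x=(d\nu^x/d\nu)^{1/2}$. The formulas
\begin{equation}\label{rep_eq}
(\s^{(3)}_xf)(\eta)=\eta_xf(\eta),\qquad
(\s^{(1)}_xf)(\eta)=r_x(\eta)f(\eta^x)
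\end{equation}
define a representation of the observables on $L^2(\nu)$. The constant function
$1$ gives a translation-invariant state $\varphi_0$ which induces $\nu$, with
$\varphi_0(\s^{(1)}_x)=\nu(r_x)$.

Let $\varphi$ be any translation-invariant ground state inducing $\nu$, with GNS
vector $\Om_\varphi$. Identify $L^2(\nu)$ with the closed subspace $\cD$ generated
from $\Om_\varphi$ by the diagonal observables. Let $g_x\in L^2(\nu)$ be the
projection of $\s^{(1)}_x\Om_\varphi$ on $\cD$. For a cylinder event $Z$, with image
$Z^x$ under the flip, the Cauchy--Schwarz inequality gives
\[
|\nu(\one_Zg_x)|=|\varphi(\one_Z\,\s^{(1)}_x\,\one_{Z^x})|
\leq\sqrt{\nu(Z)\nu^x(Z)}.
\]
By martingale convergence, $|g_x|\leq r_x$ almost everywhere. On the other hand,
the energy of $\varphi$ is at most that of $\varphi_0$, and the diagonal parts of
the two energies agree. So $\nu(g_x)=\varphi(\s^{(1)}_x)\geq\nu(r_x)$, which forces
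$g_x=r_x$.

Since $r_x$ has norm $1$, the vector $\s^{(1)}_x\Om_\varphi$ equals its projection.
Consequently $\cD$ is invariant, and the observables act on it
by~\eqref{rep_eq}. Thus $\varphi=\varphi_0$, which proves the claim.

It follows that $\om\leq2\bar\om=\om^++\om^-$. The direct sum of two inequivalent
irreducible representations has a two-dimensional commutant, so $\om$ is a convex
combination of $\om^+$ and $\om^-$. In particular this applies to any other choice
of limit point in the definition of $\om^+$. Such a state is pure and has positive
magnetization, so it equals $\om^+$. This completes the proof of
Theorem~\ref{main_thm}.\qed

\section{Appendix: paths among sparse defects}

We record the Peierls estimates used above, which are of a standard kind. Two
points of $\ZZ^D$ are \emph{$*$-adjacent} if their distance in the supremum norm
is $1$. Without the star, connectivity refers to nearest neighbours.

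For a finite set $K$, let $\fil(K)$ be the complement of the infinite component of
$\ZZ^D\setminus K$. If all $*$-components of $\cB\subset\ZZ^D$ are finite, let
$\cG(\cB)$ be the set of points that lie in none of their fills. We use one
topological fact~\cite{Tim}: if a set and its complement in $\ZZ^D$ are both
connected, then the points of the set that have a neighbour outside it form a
$*$-connected set.

\begin{lemma}\label{app_lem}
There is $\eps_0=\eps_0(D)>0$ with the following property. Let $\mu$ be a measure
of mass at most $1$ on subsets $\cB\subset\ZZ^D$, such that
$\mu(J\subseteq\cB)\leq\eps_0^{|J|}$ for all finite $J$. Then:
\begin{enumerate}
\item[(a)] almost everywhere, all $*$-components of $\cB$ are finite;
\item[(b)] $\mu(0\notin\cG(\cB))\leq1/4$;
\item[(c)] for $n\geq1$, the event that some path from $0$ to $\{\|z\|=n\}$ has fewer
than $n/2$ points in $\cG(\cB)$ has measure at most $e^{-n}$.
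\end{enumerate}
Moreover:
\begin{enumerate}
\item[(d)] Let $f:\ZZ^D\to\RR$. Suppose that $\cB$ has finite $*$-components and
contains every $z$ with $f(z)f(z')\leq0$ for some neighbour $z'$. Then $f$ is
nonzero and of one sign on $\cG(\cB)$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $C^k$ $*$-connected sets of size $k$ within distance $k$ of the
origin. This gives (a) and (b) by a union bound.

For (c), let $z_0,z_1,\dotsc$ be such a path. We construct sets $K_i$ and times
$t_i$, starting from $t_0=0$ and continuing until the path is exhausted.
\begin{itemize}
\item If $z_{t_i}\in\cG(\cB)$, put $K_i=\{z_{t_i}\}$ and $t_{i+1}=t_i+1$.
\item Otherwise, among the $*$-components of $\cB$ whose fill contains $z_{t_i}$,
let $K_i$ be one whose fill is visited latest by the path. Let $t_{i+1}-1$ be the
time of that last visit.
\end{itemize}
A path can leave $\fil(K_i)$ only from a point of $K_i$. Hence
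$z_{t_{i+1}-1}\in K_i$, except possibly at the final step.

We also claim that $z_{t_i}\in K_i$ for $i\geq1$. If not, $z_{t_i}$ lies in a finite
component of the complement of $K_i$, and so $z_{t_i-1}\in\fil(K_i)$. Then
$K_{i-1}$ is a different $*$-component of $\cB$, and it meets a finite component of
the complement of $K_i$. As it is not $*$-adjacent to $K_i$, it lies entirely in
that component. Thus $\fil(K_{i-1})\subseteq\fil(K_i)$, which contradicts the
choice of $K_{i-1}$.

The union $K$ of the $K_i$ is therefore $*$-connected, and its fill contains both
ends of the path. So $k=|K|\geq n$, and $K$ lies within distance $k$ of the origin.
Fewer than $n/2$ of its points are outside $\cB$. The measure of the event in (c)
is thus at most $\sum_{k\geq n}(2C)^k\eps_0^{k/2}$, which is at most $e^{-n}$ for
small $\eps_0$.

For (d), clearly $f\neq0$ outside $\cB$. Suppose $f(z)<0<f(z')$. Let $U$ be the
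component of $z$ in $\{f\leq0\}$, and let $U'$ be the component of $z'$ in the
complement of $U$. Both $U'$ and its complement are connected. The points outside
$U'$ with a neighbour in $U'$ therefore form a $*$-connected set. Each of them lies
in $U$ and has a neighbour where $f>0$, so they belong to a single $*$-component
$K$ of $\cB$. Every path from $z$ to $z'$ meets $K$. Hence at least one of $z,z'$
lies in $\fil(K)$.
\end{proof}

\end{document}
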